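\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Main}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\initial}{in}

\begin{document}

\title[Fr\"oberg's Conjecture for few forms and for many forms]{Fr\"oberg's Conjecture for few forms\\ and for many forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fr\"oberg's Conjecture predicts the Hilbert series of the quotient of $K[x_1,\dots,x_n]$ by $r$ generic forms. Over an infinite field of any characteristic, we prove it for $r=n+1$ and arbitrary degrees, and for $r\ge 2^{n-1}$ forms of an arbitrary common degree. For all $n$ and $r$ we prove it up to degree $2d-\sqrt{d\ln d}$, where $d\ge2$ is the least degree of a generator, and up to degree $2d-1$ if $n\ge 2d$. We also obtain new cases of Pardue's Conjecture on the initial ideal of a generic complete intersection.
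\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an infinite field and $R=K[x_1,\dots,x_n]$. An ideal $I=(f_1,\dots,f_r)$ has type $(n;d_1,\dots,d_r)$ if each $f_i$ is a form of degree $d_i\geq1$. We always assume $d_1\le\dots\le d_r$, and we write $HF$ and $HS$ for Hilbert functions and Hilbert series.

\begin{Definition}
The ideal $I$ is \emph{generic} if the coefficients of all the monomials of degree $d_i$ in $f_i$, for $i=1,\dots,r$, are algebraically independent over the prime field of $K$.
\end{Definition}

Equivalently, the statements below hold for all sequences of forms in a nonempty Zariski open set. Given a power series $S$, let $\lceil S\rceil$ be obtained by deleting its first nonpositive term and all later terms.

\begin{Conjecture}[Fr\"oberg \cite{F}]\label{Froberg}
If $I$ is generic of type $(n;d_1,\dots,d_r)$, then
$$HS_{R/I}(z)=\left\lceil\frac{\prod_{i=1}^r(1-z^{d_i})}{(1-z)^n}\right\rceil .$$
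\end{Conjecture}

The conjecture holds for $r\le n$, for $n\le 2$ \cite{F}, and for $n=3$ \cite{A}, in every characteristic. For $r=n+1$ in characteristic zero it follows from Stanley's theorem that monomial complete intersections have the strong Lefschetz property \cite{S}. That theorem fails in positive characteristic, where the case $r=n+1$ was singled out as an open problem by Lundqvist and Nicklasson \cite[Section 4.3]{LN}. For characteristic two see \cite[Corollary 4.7]{AOPP}.

A second group of results concerns forms of one degree $d$. Hochster and Laksov \cite{HL} settled degree $d+1$, and further criteria are due to Aubry \cite{Au} and to Migliore and Mir\'o-Roig \cite{MM}. Nenashev \cite{N} settled degree $d+e$ for $r$ outside an interval of length about $2\dim R_e$ around the critical value. Boij, Dannetun and Lundqvist \cite{BDL} proved the conjecture up to degree $d+2$ for $d>2$, and up to degree $2d-1$ when $n$ is sufficiently large in terms of $d$. For $n=4$ and characteristic zero, computer-assisted proofs cover $d\le9$, and $d\le 30$ when $r=6$; see Wang \cite{W}.

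Let $\initial(I)$ be the initial ideal for the degree reverse lexicographic order, and let $\max(v)$ be the largest index of a variable dividing the monomial $v$. Pardue showed that the following statement, taken for all types, is equivalent to Conjecture \ref{Froberg}.

\begin{Conjecture}[Pardue {\cite[Conjecture E]{P}}]\label{Pardue}
Let $I$ be generic of type $(n;d_1,\dots,d_n)$, and let $v$ be a minimal generator of $\initial(I)$. Then $\initial(I)$ contains all monomials of degree $\deg v$ in the variables $x_i$ with $i<\max(v)$.
\end{Conjecture}

Put $\delta_i=d_1+\dots+d_i-i$ and $\sigma_i=\min\{\delta_{i-1},\lfloor\delta_i/2\rfloor\}$. Building on work of Capaverde and Gao \cite{CG}, Trung \cite{T} proved Conjecture \ref{Pardue} when $d_i\ge\sigma_{i-1}$ for all $4\le i\le n$. He deduced Conjecture \ref{Froberg}, in any characteristic, when $r\le n+2$ and $d_i\ge\sigma_{i-1}$ for all $4\le i\le r$.

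Our first theorem removes all of these inequalities for $r=n+1$, and all but the last for $r=n+2$. Here and below the characteristic is arbitrary.

\begin{Main}\label{few}
\leavevmode
\begin{enumerate}
\item Conjecture \ref{Froberg} holds if $r\le n+1$.
\item Conjecture \ref{Froberg} holds if $r\ge n+2$ and $d_{n+2}\ge\sigma_{n+1}$.
\item Conjecture \ref{Pardue} holds if $d_i\ge\sigma_{i-1}$ for all $6\le i\le n$. In particular it holds if $n\le5$.
\end{enumerate}
\end{Main}

In characteristic zero, Theorem \ref{few} follows quickly from \cite{S} and \cite{A}. The next two theorems are new in characteristic zero as well, and they need no growth of the degrees.

\begin{Main}\label{many}
Conjecture \ref{Froberg} holds whenever at least $2^{n-1}$ of the forms have the least degree $d_1$. In particular it holds for $r\ge2^{n-1}$ forms of degree $d$, for all $n$ and $d$.
\end{Main}

So for forms of equal degree only the finitely many values $n+2\le r<2^{n-1}$ remain for each $n$, independently of the degree. In four variables these are $r=6$ and $r=7$.

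\begin{Main}\label{range}
Let $n$ and $r$ be arbitrary, let $d=d_1\geq 2$, and let $t\le 2d-1$. Conjecture \ref{Froberg} holds in all degrees up to $t$ in each of the following cases:
$$\text{\rm(a)}\ \ t\le 2d-\frac n2;\qquad \text{\rm(b)}\ \ t\le d-1+\frac n2;\qquad \text{\rm(c)}\ \ t\le 2d-\sqrt{d\ln d}.$$
In particular, it holds up to degree $2d-1$ if $n\ge2d$. Moreover, Conjecture \ref{Pardue} holds for all minimal generators whose degree $t$ satisfies {\rm(a)} or {\rm(c)}.
\end{Main}

Thus the range valid for all $n$ and $r$ grows from $d+2$ to $(2-o(1))d$, and the hypothesis that $n$ be sufficiently large in \cite{BDL} becomes $n\ge 2d$. We do not prove the full conjecture; see Remark \ref{limits}.

For Theorem \ref{few} we construct a complete intersection with the strong Lefschetz property from a chain of binary forms. Adjoining one variable at a time is a familiar device in characteristic zero \cite{HW,HP}. For Theorems \ref{many} and \ref{range} we differentiate a generic linear functional vanishing on $I_t$, and so reduce the problem to counting products of monomials. This step is inspired by the dimension count of \cite{HL} and by the description of tangent spaces to catalecticant varieties in \cite[Chapter 3]{IK}. One of our two counts sorts monomials by the parity of their exponents. The decomposition of $R$ over a subring of powers is also used in \cite{DH}, and the number $2^{n-1}$ occurs in the theorem of \cite{FOS} on sums of squares. No proof relies on a computer.

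\section{Preliminaries}

Let $M_j$ be the set of monomials of degree $j$, and $N_j=|M_j|$. Thus $N_j=\binom{j+n-1}{n-1}$ for $j\ge0$, and $N_j=0$ for $j<0$. For sets of monomials, $UW$ is the set of products. For vector spaces of forms, it is the span of the products.

The rank of a matrix cannot increase under specialization of its entries. Hence a generic ideal has the least Hilbert function among the ideals of its type. The same is true if some fixed monomials are added to all these ideals.

\begin{Lemma}\label{bracket}
Let $I$ be generic.
\begin{enumerate}
\item Suppose that Conjecture \ref{Froberg} holds for $B=R/(f_1,\dots,f_{r-1})$ and that multiplication by $f_r$ on $B$ has maximal rank in each degree. Then the conjecture holds for $R/I$.
\item Put $c_j=N_j-\sum_iN_{j-d_i}$. Then $HF_{R/I}(j)\ge\max\{0,c_j\}$. If $t<2d_1$ and equality holds for all $j\le t$, then the conjecture holds up to degree $t$.
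\end{enumerate}
\end{Lemma}

\begin{proof}
We use that a Hilbert function of a quotient of $R$ stays zero once it vanishes.

(1) Write $HS_B=\lceil S\rceil$, where $S$ is the untruncated series. Maximal rank gives $HS_{R/I}=\lceil(1-z^{d_r})\lceil S\rceil\rceil$. Let $j$ be the degree of the first nonpositive coefficient of $S$, if there is one. The series $(1-z^{d_r})S$ and $(1-z^{d_r})\lceil S\rceil$ agree below degree $j$, and both have a nonpositive coefficient in degree $j$. So they have the same truncation.

(2) The inequality counts the monomial multiples of the $f_i$. For $j<2d_1$, the number $c_j$ is the coefficient of $z^j$ in $\prod_i(1-z^{d_i})/(1-z)^n$.
\end{proof}

\begin{Lemma}\label{shadow}
If $U\subseteq M_j$, with $j\geq0$, then $|UM_1|/N_{j+1}\ge|U|/N_j$.
\end{Lemma}

\begin{proof}
Give the pair $(u,x_l)\in U\times M_1$ a weight equal to the exponent of $x_l$ in $ux_l$. The total weight is $(j+n)|U|$. The pairs with a given product weigh at most $j+1$ together. Finally, $N_{j+1}/N_j=(j+n)/(j+1)$.
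\end{proof}

A set $U\subseteq M_a$ is \emph{strongly stable} if $x_iu/x_j\in U$ whenever $u\in U$, $x_j\mid u$ and $i<j$. The next lemma is the usual compression argument for sumsets; compare \cite{GG}. It takes the place of generic initial ideals, which need not be strongly stable in positive characteristic.

\begin{Lemma}\label{compress}
Let $U\subseteq M_a$, $W\subseteq M_b$ and $c\ge0$. There are strongly stable sets $U'\subseteq M_a$ and $W'\subseteq M_b$ with $|U'|=|U|$, $|W'|=|W|$ and $|U'W'M_c|\le|UWM_c|$. If $U=W$, one can take $U'=W'$.
\end{Lemma}

\begin{proof}
Fix $i<j$. Call a \emph{line} the set of all monomials of a given degree with given exponents in the variables other than $x_i,x_j$. Order each line by increasing exponent of $x_j$. Let $C(U)$ be obtained by replacing the part of $U$ on each line by the initial segment of the same size.

The product of two lines is a line. Subsets of two lines of sizes $k,l\ge1$ have at least $k+l-1$ products. The products of initial segments of these sizes form exactly the initial segment of size $k+l-1$. Hence $C(U)C(W)\subseteq C(UW)$. As $C(M_c)=M_c$, we get $C(U)C(W)M_c\subseteq C(UWM_c)$.

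Apply these operations to $U$ and $W$ simultaneously, for varying $i<j$. Every change decreases the sum of $\sum_l l\alpha_l$ over the monomials $x^\alpha$ of the two sets. So we reach sets fixed by all the operations, and these are strongly stable.
\end{proof}

\section{Main results}

We begin with complete intersections. Let $A$ be a finite-dimensional graded $K[x]$-module. We say that $A$ is \emph{$\delta$-symmetric for $x$} if $x^{\delta-2i}\colon A_i\to A_{\delta-i}$ is bijective for all integers $i\le\delta/2$.

Decompose such a module into graded cyclic summands. Each summand is again $\delta$-symmetric, so it has the form $(K[x]/(x^m))(-a)$ with $2a+m-1=\delta$. It follows that
\begin{equation}\label{maxrank}
x^k\colon A_i\to A_{i+k}\ \text{ is injective if }2i+k\le\delta,\ \text{ and surjective if }2i+k\ge\delta.
\end{equation}

\begin{Lemma}\label{binary}
Let $m,d\ge1$ and $s=m+d-2$. For all $G$ in a nonempty open subset of $K[x,y]_d$, the coefficient of $y^d$ in $G$ is nonzero and $K[x,y]/(x^m,G)$ is $s$-symmetric for $y$.
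\end{Lemma}

\begin{proof}
If $y^d$ occurs in $G$, the quotient is a complete intersection, with Hilbert function symmetric about $s/2$. So it suffices that $(x^m,y^{s-2i},G)$ contain all forms of degree $s-i$, for each $0\le i<s/2$. These are finitely many open conditions on $G$. We show that each of them is nonempty.

A monomial $x^py^{s-i-p}$ outside $(x^m,y^{s-2i})$ satisfies $i+1\le p\le m-1$. Its exponent of $y$ is therefore at least $d-1-i$. So it is divisible by $x^ay^{d-a}$, where $a=\min\{i+1,d\}$. Thus $G=x^ay^{d-a}$ satisfies the $i$-th condition.
\end{proof}

\begin{Theorem}\label{SLP}
For all $d_1,\dots,d_n$ there are binary forms $G_i$ of degree $d_i$ such that
$$R/\bigl(x_1^{d_1},G_2(x_1,x_2),\dots,G_n(x_{n-1},x_n)\bigr)$$
is a complete intersection which is $\delta_n$-symmetric for $x_n$. Consequently, generic complete intersections have the strong Lefschetz property in every characteristic.
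\end{Theorem}

\begin{proof}
The case $n=1$ is clear. Let $A$ be the algebra constructed for $n-1$ variables, and put $x=x_{n-1}$, $y=x_n$. Write
$$A=\bigoplus_j(K[x]/(x^{m_j}))(-a_j),\qquad 2a_j+m_j-1=\delta_{n-1}.$$
Choose $G_n$ of degree $d_n$ satisfying Lemma \ref{binary} for all the $m_j$. Since $y^{d_n}$ occurs in $G_n$, the algebra $A[y]/(G_n)$ is an Artinian complete intersection. As a $K[x,y]$-module it is
$$\bigoplus_j\bigl(K[x,y]/(x^{m_j},G_n)\bigr)(-a_j).$$
The $j$-th summand is $(2a_j+m_j+d_n-2)$-symmetric for $y$, and this number equals $\delta_n$ for every $j$. This proves the first assertion.

By \eqref{maxrank}, all powers of $x_n$ have maximal rank on this algebra. By semicontinuity they have maximal rank on a generic complete intersection.
\end{proof}

We turn to an arbitrary number of forms. From now until the end of the section, $n\ge2$. For a linear functional $\varphi$ on $R_t$ and $0\le a\le t$, put
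$$J_a=\{u\in R_a:\varphi(uR_{t-a})=0\},\qquad h(a)=N_a-\dim J_a,$$
and let $h(a)=0$ for $a<0$. The number $h(a)$ is the rank of the pairing $(u,w)\mapsto\varphi(uw)$ on $R_a\times R_{t-a}$, so $h(a)=h(t-a)$. Also $J_aR_1\subseteq J_{a+1}$ for $a<t$.

\begin{Proposition}\label{tangent}
Let $I$ be generic and $t\geq0$. After a change of the coefficient field, there is a functional $\varphi$ on $R_t$ such that, for $0\le a\le t$,
$$HF_{R/I}(t)+\sum_{i=1}^rh(t-d_i)\le N_t-\dim J_aJ_{t-a}.$$
\end{Proposition}

\begin{proof}
Write $f_i=\sum_{m\in M_{d_i}}c_{i,m}m$, and let $L$ be the field generated by the $c_{i,m}$. We may compute $q=HF_{R/I}(t)$ over $L$ or over any extension of $L$. Let $\varphi_1,\dots,\varphi_q$ be a basis, defined over $L$, of the functionals vanishing on $I_t$. We work over $L(y_1,\dots,y_q)$, where the $y_j$ are new indeterminates, and set $\varphi=\sum_jy_j\varphi_j$.

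Let $D$ be the partial derivative with respect to one of the $c_{i,m}$ or $y_j$. It acts on the coefficients of forms and on the values of functionals at monomials. Thus $D(\varphi(p))=(D\varphi)(p)+\varphi(Dp)$ for $p\in R_t$. For $u\in J_a$ and $w\in J_{t-a}$ we obtain
$$0=D(\varphi(uw))=(D\varphi)(uw)+\varphi((Du)w)+\varphi(u\,Dw)=(D\varphi)(uw).$$
So $D\varphi$ lies in the space $T$ of functionals vanishing on $J_aJ_{t-a}$. This space has dimension $N_t-\dim J_aJ_{t-a}$. Consider the linear map
$$\Theta\colon T\longrightarrow\bigoplus_{d_l\le t}(R_{t-d_l})^*,\qquad\psi\longmapsto\bigl(v\mapsto\psi(f_lv)\bigr)_l.$$
Its kernel contains the $q$ independent functionals $\varphi_j=\partial\varphi/\partial y_j$.

Now take $D=\partial/\partial c_{i,m}$, with $d_i\le t$, and differentiate the identity $\varphi(f_lv)=0$ for a monomial $v$. We find that the $i$-th component of $\Theta(D\varphi)$ is $v\mapsto-\varphi(mv)$, and that the other components are zero. As $m$ runs through $M_{d_i}$, these functionals span a space of dimension $h(d_i)=h(t-d_i)$. Hence $\Theta$ has rank at least $\sum_ih(t-d_i)$, and the inequality follows.
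\end{proof}

To use Proposition \ref{tangent} we need lower bounds for products. The first is strongest when there are few variables.

\begin{Proposition}\label{parity}
Let $U\subseteq M_e$ with $|U|=(1-\mu)N_e$, where $e\geq0$, and let $t\ge2e$. Then
$$N_t-|UUM_{t-2e}|\le\mu\max\{N_t,\,2^{n-1}N_e\}.$$
\end{Proposition}

\begin{proof}
By Lemma \ref{compress} we may assume that $U$ is strongly stable. Put $\lambda=1-\mu$ and
$$U_j=\begin{cases}UM_{j-e}&\text{if }j\ge e,\\ \{u\in M_j:ux_n^{e-j}\in U\}&\text{if }j<e.\end{cases}$$
In particular $U_j=\emptyset$ for $j<0$. Strong stability gives $U_jM_1\subseteq U_{j+1}$ for all $j$.

There are $N_j-N_{j-1}$ monomials of degree $j\geq0$ not divisible by $x_n$. Let $\theta_j$ be the proportion of them which lie in $U_j$. By Lemma \ref{shadow} in $n-1$ variables, $\theta_j$ is nondecreasing in $j$. Since $x_nU_{j-1}\subseteq U_j$,
$$|U_j|-|U_{j-1}|\ge\theta_j(N_j-N_{j-1}),$$
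with equality for $j\le e$. Put $\theta=\theta_e$. We sum the inequalities above $e$, where $\theta_j\ge\theta$, and the equalities up to $e$, where $\theta_j\le\theta$. This gives
\begin{equation}\label{linear}
|U_j|\ge|U|+\theta(N_j-N_e)\qquad\text{for every integer }j.
\end{equation}
For $j=-1$ it says that $\lambda\le\theta$.

Every monomial of degree $t$ is uniquely $u^2\varepsilon$ with $\varepsilon$ squarefree. There are $2^{n-1}$ squarefree monomials $\varepsilon$ with $\deg\varepsilon\equiv t\pmod 2$. For each of them put $j(\varepsilon)=(t-\deg\varepsilon)/2$, so that $N_t=\sum_\varepsilon N_{j(\varepsilon)}$.

We claim that $u^2\varepsilon\in UUM_{t-2e}$ whenever $u\in U_j$ with $j=j(\varepsilon)$. If $j\ge e$, this holds because $u$ is a multiple of an element of $U$. If $j<e$, then $\deg\varepsilon=t-2j\ge2(e-j)$. So $\varepsilon$ is divisible by a product $\varepsilon_1\varepsilon_2$ of two monomials of degree $e-j$. Both $u\varepsilon_1$ and $u\varepsilon_2$ lie in $U_e=U$, which proves the claim.

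Summing \eqref{linear} over $\varepsilon$ now gives
$$|UUM_{t-2e}|\ge2^{n-1}\lambda N_e+\theta(N_t-2^{n-1}N_e).$$
Therefore
$$N_t-|UUM_{t-2e}|\le(1-\theta)N_t+(\theta-\lambda)\,2^{n-1}N_e.$$
The coefficients $1-\theta$ and $\theta-\lambda$ are nonnegative and their sum is $\mu$.
\end{proof}

The second bound is strongest when there are many variables. It uses Harris' inequality \cite{H}: two events which are nondecreasing in each of finitely many independent real random variables are nonnegatively correlated. The eigenvalues in the proof are known, see \cite{KZ}, but we include their short computation.

\begin{Proposition}\label{polya}
Let $0\le e<d$ and $t=e+d$, and assume $nN_d\ge2(e+n)N_e$. Let $U\subseteq M_e$ and $W\subseteq M_d$ have complements of the same size $\mu N_e$. Then $N_t-|UW|\le\mu N_t$.
\end{Proposition}

\begin{proof}
By Lemma \ref{compress} we may assume that $U$ and $W$ are strongly stable. Put $\lambda=1-\mu$.

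Choose independent uniform points $p_1,\dots,p_{n-1},s_1,\dots,s_t$ in $[0,1]$. Attach to $s_k$ the variable $x_i$ with $i=1+|\{l:p_l<s_k\}|$. For $S\subseteq\{1,\dots,t\}$, let $m_S$ be the product of the variables attached to the $s_k$ with $k\in S$. The $p_l$ cut $[0,1]$ into intervals of lengths $\xi_1,\dots,\xi_n$, and $\xi$ is uniformly distributed on the simplex. Given $\xi$, the attached variables are independent with law $\xi$. The Dirichlet integral
\begin{equation}\label{dirichlet}
\mathbb E[\xi^\alpha]=\frac{(n-1)!\,\alpha_1!\cdots\alpha_n!}{(|\alpha|+n-1)!}
\end{equation}
shows that $m_S$ is uniformly distributed on $M_{|S|}$.

Fix disjoint sets $S,S'$ of size $e$. Let $u=m_S$ and $u'=m_{S'}$, and let $w,w'$ be the monomials of the complements of $S,S'$. Then $uw=u'w'$ is uniform on $M_t$. By symmetry,
\begin{equation}\label{twotries}
\frac{|UW|}{N_t}\ge\mathbb P(u\in U\text{ or }u'\in U)-2\,\mathbb P(u\in U,\ w\notin W).
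\end{equation}
By strong stability, the events $u\in U$ and $w\in W$ are nondecreasing in each $p_l$ and in each $-s_k$. Harris' inequality gives
\begin{equation}\label{harris}
\mathbb P(u\in U,\ w\notin W)\le\lambda\mu N_e/N_d.
\end{equation}

To estimate the first term of \eqref{twotries}, define an operator on real functions on $M_e$ by $(Pf)(x^\alpha)=\mathbb E[f(u')\mid u=x^\alpha]$. It is self-adjoint for the uniform measure, since $(u,u')$ and $(u',u)$ have the same law. Let $V_k$ be the space of functions given by polynomials of degree at most $k$ in the exponents. It is spanned by the functions
$$f_\kappa(x^\alpha)=\prod_i\alpha_i(\alpha_i-1)\cdots(\alpha_i-\kappa_i+1),\qquad|\kappa|\le k.$$
The space $V_e$ contains all functions, because for $|\kappa|=e$ the function $f_\kappa$ is nonzero exactly at $x^\kappa$.

For $|\kappa|=k$ we have $\mathbb E[f_\kappa(u')\mid\xi]=e(e-1)\cdots(e-k+1)\,\xi^\kappa$. By \eqref{dirichlet},
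$$(Pf_\kappa)(x^\alpha)=\gamma_k\prod_i(\alpha_i+1)\cdots(\alpha_i+\kappa_i),\qquad\gamma_k=\prod_{l=0}^{k-1}\frac{e-l}{e+n+l}.$$
So $P$ preserves $V_k$ and acts on $V_k/V_{k-1}$ as the scalar $\gamma_k$. Its eigenvalues on the orthogonal complement of the constants are therefore at most $\gamma_1=e/(e+n)$. The indicator function of $U$ has mean $\lambda$ and variance $\lambda\mu$. Hence $\mathbb P(u\in U,\ u'\in U)\le\lambda^2+\gamma_1\lambda\mu$, and
$$\mathbb P(u\in U\text{ or }u'\in U)\ge\lambda+\lambda\mu\,\frac n{e+n}.$$
Together with \eqref{twotries}, \eqref{harris} and the hypothesis, this yields
$$\frac{|UW|}{N_t}\ge\lambda+\lambda\mu\left(\frac n{e+n}-\frac{2N_e}{N_d}\right)\ge\lambda.\qedhere$$
\end{proof}

\begin{Theorem}\label{degreewise}
Let $I$ be generic of type $(n;d_1,\dots,d_r)$, with $n\geq 2$. Put $d=d_1$, let $0\le e<d$, and put $t=d+e$. Assume one of the following:
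\begin{enumerate}
\item[(i)] $N_t\ge2^{n-1}N_e$;
\item[(ii)] $\sum_iN_{t-d_i}\ge2^{n-1}N_e$;
\item[(iii)] $nN_d\ge2(e+n)N_e$.
\end{enumerate}
Then $HF_{R/I}(t)=\max\{0,\,N_t-\sum_iN_{t-d_i}\}$.
\end{Theorem}

\begin{proof}
Take $\varphi$ as in Proposition \ref{tangent}, and write $h(e)=h(d)=\mu N_e$, with $0\le\mu\le1$. Let $L_a\subseteq M_a$ be the set of initial monomials of the nonzero elements of $J_a$. Then $|L_a|=\dim J_a$ and $L_aM_1\subseteq L_{a+1}$. By Lemma \ref{shadow}, $h(a)\ge\mu N_a$ for all $a\le e$. This applies to $a=t-d_i$ for every $i$. Since $\dim J_eJ_d\ge|L_eL_d|$, Proposition \ref{tangent} gives
$$HF_{R/I}(t)\le N_t-|L_eL_d|-\mu\sum_iN_{t-d_i}.$$

In case (iii) put $C=N_t$, and in the other cases put $C=\max\{N_t,2^{n-1}N_e\}$. We claim that $N_t-|L_eL_d|\le\mu C$. In case (iii) this is Proposition \ref{polya}. In the other cases it follows from Proposition \ref{parity}, because $L_eL_d\supseteq L_eL_eM_{t-2e}$. Thus
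$$HF_{R/I}(t)\le\mu\Bigl(C-\sum_iN_{t-d_i}\Bigr)\le\max\Bigl\{0,\,C-\sum_iN_{t-d_i}\Bigr\}.$$
In each of the three cases, either $C=N_t$ or $C\le\sum_iN_{t-d_i}$. This gives the required upper bound. The lower bound is in Lemma \ref{bracket}(2).
\end{proof}

\section{Applications to Fr\"oberg's and Pardue's Conjectures}

We need Pardue's passage from Hilbert functions to initial ideals \cite{P} in a form which keeps track of the degree.

\begin{Lemma}\label{transfer}
Let $I$ be generic of type $(n;d_1,\dots,d_r)$. Let $v$ be a minimal generator of $\initial(I)$ with $\deg v=t$ and $\max(v)=m\ge2$. Suppose that Conjecture \ref{Froberg} holds up to degree $t$ for the types $(m;d_1,\dots,d_r)$ and $(m-1;d_1,\dots,d_r)$. Then $\initial(I)$ contains all monomials of degree $t$ in $x_1,\dots,x_{m-1}$.
\end{Lemma}

\begin{proof}
The image of $I$ in $K[x_1,\dots,x_k]=R/(x_{k+1},\dots,x_n)$ is generic. Its initial ideal is the image of $\initial(I)$, by \cite[Proposition 15.12]{E}. So the Hilbert function $H_k$ of the quotient counts the monomials in $x_1,\dots,x_k$ outside $\initial(I)$.

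Such a monomial in $x_1,\dots,x_m$ either does not involve $x_m$, or is $x_m$ times another such monomial. Since $v/x_m\notin\initial(I)$ and $v\in\initial(I)$, we get
$$H_m(t)<H_{m-1}(t)+H_m(t-1).$$
Suppose that $H_{m-1}(t)>0$. Then the coefficients of $\prod_i(1-z^{d_i})/(1-z)^{m-1}$ are positive up to degree $t$. So are their partial sums, which are the coefficients of $\prod_i(1-z^{d_i})/(1-z)^m$. The hypothesis now gives $H_m(t)=H_{m-1}(t)+H_m(t-1)$, a contradiction.
\end{proof}

For generators with $\max(v)=1$, Conjecture \ref{Pardue} asserts nothing.

\begin{proof}[Proof of Theorem \ref{few}]
(1) We may assume $r=n+1$. Let $a_j$ be the Hilbert function of a complete intersection of type $(n;d_1,\dots,d_n)$, and put $k=d_{n+1}$. Add $x_n^k$ to the ideal of Theorem \ref{SLP}. By \eqref{maxrank}, the quotient has Hilbert function $\max\{0,a_j-a_{j-k}\}$. This is an upper bound for $HF_{R/I}(j)$. Hence $f_{n+1}$ has maximal rank on the complete intersection $R/(f_1,\dots,f_n)$, and Lemma \ref{bracket}(1) applies.

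(2) Put $\sigma=\sigma_{n+1}$ and let $j>\sigma$. Either $j>\delta_n$, or $2j\ge\delta_{n+1}+1=\delta_n+k$. In the first case $a_j=0$, and in the second $a_j\le a_{j-k}$ by \eqref{maxrank}. So $R/(f_1,\dots,f_{n+1})$ vanishes above degree $\sigma$.

Let $i\ge n+2$ and $B=R/(f_1,\dots,f_{i-1})$. Since $d_i\ge\sigma$, the only multiplication map by $f_i$ which can have nonzero source and target is $B_0\to B_\sigma$, for $d_i=\sigma$. If $B_\sigma\ne0$, this map is nonzero by genericity of $f_i$. We conclude by Lemma \ref{bracket}(1) and induction on $i$.

(3) By Lemma \ref{transfer} it suffices to have Conjecture \ref{Froberg} for the types $(m;d_1,\dots,d_n)$ with $1\le m\le n$. For $m\le3$ it holds by \cite{F,A}. For $m\ge n-1$ it holds by (1). For $4\le m\le n-2$ the hypothesis gives $d_{m+2}\ge\sigma_{m+1}$, so it holds by (2).
\end{proof}

In the next two proofs we may assume $n\ge2$. We shall use that $HF_{R/I}(t)=N_t$ for $t<d_1$, and that
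\begin{equation}\label{ratio}
\frac{N_t}{N_e}=\prod_{j=1}^{n-1}\frac{t+j}{e+j}\qquad(t,e\ge0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{many}]
Put $d=d_1$. Condition (ii) of Theorem \ref{degreewise} holds for every $d\le t\le2d-1$. So the conjecture holds up to degree $2d-1$, by Lemma \ref{bracket}(2). For $t=2d-1$ and $e=d-1$, every factor in \eqref{ratio} is at most $2$. Hence
$$N_{2d-1}\le2^{n-1}N_{d-1}\le\sum_iN_{2d-1-d_i}.$$
Both $R/I$ and the predicted series therefore vanish from degree $2d-1$ on.
\end{proof}

\begin{proof}[Proof of Theorem \ref{range}]
Each of (a), (b), (c) persists when $t$ decreases. By Lemma \ref{bracket}(2), it is enough to verify a hypothesis of Theorem \ref{degreewise} when $t\ge d$. Put $e=t-d$ and $g=2d-t=d-e$, so that $t=2e+g$ and $1\le g\le d$.

(a) Here $g\ge n/2$. Put $c=e+n/2$ and, for $1\le j\le n-1$, put $s=j-n/2$. Then
$$(t+j)(t+n-j)\ge4c^2-s^2\ge4(c^2-s^2)=4(e+j)(e+n-j).$$
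Multiplying over $j$ and using \eqref{ratio}, we get $(N_t/N_e)^2\ge4^{n-1}$. This is (i).

(b) Here $n\ge2(e+1)$, so
$$\frac{N_d}{N_e}\ge\frac{N_{e+1}}{N_e}=\frac{e+n}{e+1}\ge\frac{2(e+n)}n.$$
This is (iii).

(c) Here $g^2\ge d\ln d>1$, so $g\ge2$. By (a) we may assume $n-1\ge2g$. Since $1+2x\ge3^x$ for $0\le x\le1$,
$$\frac{N_d}{N_e}=\prod_{i=e+1}^d\Bigl(1+\frac{n-1}i\Bigr)\ge\Bigl(1+\frac{2g}d\Bigr)^g\ge3^{g^2/d}\ge d.$$
Moreover $d\ge1+d/g=2+e/g\ge2+2e/n$. This is again (iii).

Finally, (a) and (c) persist when $n$ decreases. So the assertion about Conjecture \ref{Pardue} follows from Lemma \ref{transfer}.
\end{proof}

\begin{Example}
Let $I$ be generic of type $(6;3,3,3,3,3,5)$. Then $d_5=3<4=\sigma_4$, so the results of \cite{T} do not apply. Since $d_6=5=\sigma_5$, Theorem \ref{few} gives Conjecture \ref{Pardue} for $I$. It also gives Conjecture \ref{Froberg} for six forms of these degrees in four or five variables.
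\end{Example}

\begin{Example}
Take eight generic forms of any degree $d$ in four variables. By Theorem \ref{many}, the quotient has Hilbert function $N_t-8N_{t-d}$ for $t\le2d-2$, and is zero afterwards. Its last nonzero value is $\binom{2d+1}3-8\binom{d+1}3=d$.
\end{Example}

\begin{Remark}\label{limits}
The ratio $N_{2d-1}/N_{d-1}$ and the ratio $N_{2d}/N_d$ both tend to $2^{n-1}$ as $d$ grows. So for $r<2^{n-1}$ forms of large degree $d$, the quotient is nonzero in degree $2d$, where the Koszul relations begin. Thus Theorem \ref{many} covers exactly those $r$ for which, whatever the value of $d$, the quotient ends before these relations appear. Our estimates give nothing beyond degree $2d$. In particular the case $r=n+2$ remains open in general.

Even below degree $2d$ our result is incomplete, because for $4\le n<2d$ Theorem \ref{range} can miss the last few degrees. The proof of Theorem \ref{degreewise} would give the conjecture up to degree $2d-1$, for all $n$ and $r$, if Proposition \ref{polya} held without the hypothesis $nN_d\ge2(e+n)N_e$. We have not been able to prove or disprove this discrete inequality of Brunn--Minkowski type.
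\end{Remark}

\begin{thebibliography}{99}

\bibitem{AOPP} K. A. Adiprasito, R. Oba, S. A. Papadakis, V. Petrotou, \emph{Parseval--Rayleigh identities for homogeneous complete intersections}, arXiv:2511.05288.

\bibitem{A} D. Anick, \emph{Thin algebras of embedding dimension three}, J. Algebra 100 (1986), 235--259.

\bibitem{Au} M. Aubry, \emph{S\'erie de Hilbert d'une alg\`ebre de polyn\^omes quotient}, J. Algebra 176 (1995), 392--416.

\bibitem{BDL} M. Boij, E. Dannetun, S. Lundqvist, \emph{Independence of generic forms and the Fr\"oberg conjecture}, arXiv:2605.03872.

\bibitem{CG} J. Capaverde, S. Gao, \emph{Gr\"obner bases of generic ideals}, arXiv:1711.05309.

\bibitem{DH} T. H. Dinh, T. H. Ha, \emph{Frobenius dilation of Hilbert function, Demailly's conjecture, and varieties of powers}, arXiv:2609.06767.

\bibitem{E} D. Eisenbud, \emph{Commutative Algebra with a View Toward Algebraic Geometry}, Springer, 1995.

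\bibitem{F} R. Fr\"oberg, \emph{An inequality for Hilbert series of graded algebras}, Math. Scand. 56 (1985), 117--144.

\bibitem{FOS} R. Fr\"oberg, G. Ottaviani, B. Shapiro, \emph{On the Waring problem for polynomial rings}, Proc. Natl. Acad. Sci. USA 109 (2012), 5600--5602.

\bibitem{GG} R. J. Gardner, P. Gronchi, \emph{A Brunn--Minkowski inequality for the integer lattice}, Trans. Amer. Math. Soc. 353 (2001), 3995--4024.

\bibitem{HW} T. Harima, J. Watanabe, \emph{The finite free extension of Artinian $K$-algebras with the strong Lefschetz property}, Rend. Sem. Mat. Univ. Padova 110 (2003), 119--146.

\bibitem{H} T. E. Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. 56 (1960), 13--20.

\bibitem{HP} J. Herzog, D. Popescu, \emph{The strong Lefschetz property and simple extensions}, preprint, 2005.

\bibitem{HL} M. Hochster, D. Laksov, \emph{The linear syzygies of generic forms}, Comm. Algebra 15 (1987), 227--239.

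\bibitem{IK} A. Iarrobino, V. Kanev, \emph{Power Sums, Gorenstein Algebras, and Determinantal Loci}, Lecture Notes in Math. 1721, Springer, 1999.

\bibitem{KZ} K. Khare, H. Zhou, \emph{Rates of convergence of some multivariate Markov chains with polynomial eigenfunctions}, Ann. Appl. Probab. 19 (2009), 737--777.

\bibitem{LN} S. Lundqvist, L. Nicklasson, \emph{On the structure of monomial complete intersections in positive characteristic}, arXiv:1604.06820.

\bibitem{MM} J. Migliore, R. M. Mir\'o-Roig, \emph{Ideals of general forms and the ubiquity of the weak Lefschetz property}, J. Pure Appl. Algebra 182 (2003), 79--107.

\bibitem{N} G. Nenashev, \emph{A note on Fr\"oberg's conjecture for forms of equal degrees}, C. R. Math. Acad. Sci. Paris 355 (2017), 272--276.

\bibitem{P} K. Pardue, \emph{Generic sequences of polynomials}, J. Algebra 324 (2010), 579--590.

\bibitem{S} R. Stanley, \emph{Weyl groups, the hard Lefschetz theorem, and the Sperner property}, SIAM J. Algebraic Discrete Methods 1 (1980), 168--184.

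\bibitem{T} V. D. Trung, \emph{The initial ideal of generic sequences and Fr\"oberg's Conjecture}, arXiv:1803.04997.

\bibitem{W} Q. Wang, \emph{Fr\"oberg's conjecture for products of linear forms: split powers and inherited syzygies}, arXiv:2608.24797.

\end{thebibliography}

\end{document}
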